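\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\RCD{\mathrm{RCD}}
\def\tr{\operatorname{tr}}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}}
\def\Leb{\mathrm{Leb}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Collapsed limits under intermediate Ricci bounds]{Collapsed limits and asymptotic cones under lower intermediate Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the study of non-negatively curved manifolds whose volume collapses at infinity, we ask how much of the structure of Alexandrov limits survives under weaker curvature conditions. We show that a Gromov--Hausdorff limit of $n$-manifolds with $\Ric_k\geq k\kappa$, if it has dimension $m>k$, is a non-collapsed $\RCD((m-1)\kappa,m)$ space for its Hausdorff measure. No assumption is made on volume. With $k=2$ this applies to manifolds of non-negative $1$-isotropic curvature. When $m\geq k+2$ we also show that tangent cones are unique at every point. Likewise, manifolds with $\Ric_{n-2}\geq0$ and Euclidean volume growth have a unique asymptotic cone.
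\end{abstract}

\maketitle

\section{Introduction}

The geometry at infinity of a complete non-compact manifold $(M^n,g)$ with $\mathrm{sec}\geq0$ is tame whatever its volume growth. The Busemann function is a convex exhaustion, and the asymptotic cone is a metric cone of integer dimension. This tameness underlies the recent work relating volume growth to integral curvature. Chan--Lee--Li \cite{CLL} proved that a complete metric on $\R^3$ with $\mathrm{sec}\geq0$ has Euclidean volume growth if and only if its curvature decays quadratically on average. See also Hu \cite{Hu} and Xu \cite{Xu}, and Chan--Lee \cite{CL} for non-negative complex sectional curvature in all dimensions.

Under weaker conditions the collapsed case is the main difficulty. If only $\Ric\geq0$ is assumed, the scalar curvature integral is no longer controlled, as shown by Hao--Zhu \cite{HZ}. Collapsed Ricci limit spaces may have non-integer Hausdorff dimension by Pan--Wei \cite{PW}, and may contain no manifold point by Hupp--Naber--Wang \cite{HNW}. Topping \cite{Top} has proposed non-negative $1$-isotropic curvature (weakly PIC1) as the right substitute in higher dimensions for three-dimensional $\Ric\geq0$. However, the convexity arguments available for $\mathrm{sec}\geq0$ break down there: the Busemann function can fail to be proper even when the curvature operator is $2$-positive \cite{Bus}.

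We study collapse along the whole scale between these conditions. For $1\leq k\leq n-1$, write $\Ric_k\geq k\kappa$ if
\[
\sum_{j=1}^k\mathrm{sec}(v,e_j)\geq k\kappa\quad\text{for all orthonormal }v,e_1,\dots,e_k.
\]
The case $k=1$ is $\mathrm{sec}\geq\kappa$, the case $k=n-1$ is $\Ric\geq(n-1)\kappa$, and the condition weakens as $k$ increases. Weakly PIC1 implies $\Ric_2\geq0$ \cite{Top}. If $X$ is a pointed Gromov--Hausdorff limit of complete $n$-manifolds with such a bound, then by Colding--Naber \cite{CN1} there is an integer $m$ such that almost every tangent cone of $X$ is $\R^m$. We call $m$ the \emph{dimension} of $X$. The two ends of the scale are understood through the work of Burago--Gromov--Perelman, Petrunin, Zhang--Zhu and Cheeger--Colding:

\begin{thm}[\cite{BGP,Pet,ZZ,CC}]\label{thm:known}
Let $(X,d)$ be an $m$-dimensional limit of complete $n$-manifolds with $\Ric_k\geq k\kappa$, where $m\geq2$. If either $k=1$ or $m=n$, then $(X,d,\HH^m)$ is an $\RCD((m-1)\kappa,m)$ space.
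\end{thm}

Spaces with this property are called \emph{non-collapsed} \cite{DG}. It is natural to ask whether the two cases are instances of a single statement. Our first main result says that they are.

\begin{thm}\label{thm:main}
Suppose $(X,d)$ is a pointed Gromov--Hausdorff limit of complete $n$-manifolds with $\Ric_k\geq k\kappa$, where $\kappa\in\R$. If $X$ has dimension $m>k$, then $\HH^m$ is locally finite on $X$ and $(X,d,\HH^m)$ is an $\RCD((m-1)\kappa,m)$ space.
\end{thm}

The range $m>k$ cannot be enlarged. For $k\geq2$, let $N^k$ be a hyperbolic manifold scaled so that $\Ric=-k$. Its products with short circles have $\Ric_k\geq-k$, and they converge to $N$, which is not $\RCD(-(k-1),k)$. The examples of \cite{PW,HNW}, where $k=n-1\geq m$, show that the qualitative conclusions below can also fail outside this range.

\begin{cor}\label{cor:structure}
In the setting of Theorem~\ref{thm:main}:
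\begin{enumerate}
\item[(i)] $X$ has Hausdorff dimension $m$, and $\HH^m$ satisfies the $m$-dimensional Bishop--Gromov inequality;
\item[(ii)] every tangent cone of $X$ is an $m$-dimensional metric cone;
\item[(iii)] away from a set of Hausdorff dimension at most $m-2$, $X$ is a topological manifold with boundary;
\item[(iv)] if $X$ is a smooth Riemannian manifold, then it satisfies $\Ric_k\geq k\kappa$.
\end{enumerate}
In particular, these conclusions hold with $k=2$ and $\kappa=0$ for every asymptotic cone of dimension at least three of a complete weakly PIC1 manifold.
\end{cor}

For the base of a Riemannian submersion, the curvature bounds above follow from O'Neill's formula; compare Pro--Wilhelm \cite{ProW} for what goes wrong under a Ricci bound alone. Theorem~\ref{thm:main} can be viewed as a Gromov--Hausdorff version of that formula, with no fibration assumed. For smooth manifolds, an optimal transport characterization of $\Ric_k$ bounds was given by Ketterer--Mondino \cite{KeM}.

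Our second result concerns uniqueness. Under a Ricci bound, tangent cones and asymptotic cones need not be unique even without collapse, by examples of Perelman \cite{Per} and Colding--Naber \cite{CN2}. In those examples $m=k+1$. One further dimension restores uniqueness.

\begin{thm}\label{thm:unique}
Let $X$ be as in Theorem~\ref{thm:main}, with $m\geq k+2$. Then $X$ has a unique tangent cone at every point. If $\kappa=0$ and $\lim_{r\to\infty}r^{-m}\HH^m(B_r)>0$, then the tangent cone of $X$ at infinity is also unique.

In particular, a complete $n$-manifold with $\Ric_{n-2}\geq0$ and Euclidean volume growth has a unique asymptotic cone. This includes weakly PIC1 manifolds of dimension $n\geq4$ with Euclidean volume growth.
\end{thm}

These results describe each limit space separately. We do not compare different collapsed asymptotic cones of one manifold, and we do not settle Topping's conjecture that open PIC1 manifolds are diffeomorphic to $\R^n$.

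The difficulty in Theorem~\ref{thm:main} is that the known curvature bound on $X$ holds for the limit measure $\nu$, which on a set of full measure equals $\theta\HH^m$. The density $\theta$ records the volume of the lost directions, and has no a priori upper or lower bound. We remove it in three steps. First, Hessian comparison is linear, so its trace over the surviving directions passes to the limit. Second, a heat kernel identity shows that the derivative of $\log\theta$ along an optimal transport with potential $\varphi$ is $\Delta\varphi-\tr\nabla^2\varphi$. This yields Bishop's inequality for $\HH^m$, which we read as a lower bound for the determinant of the mixed Hessian of $d^2/2$. Third, a two-point maximum principle combines the trace and determinant bounds into the Riccati inequality for Jacobians.

Several ideas are borrowed. The use of the heat kernel to relate $\theta$ to $\Delta-\tr\nabla^2$ goes back to Brena--Gigli--Honda--Zhu \cite{BGHZ}, who assume a lower bound on the density. Our identity is a commutator formula in the style of Ambrosio--Trevisan \cite{AT}. The regularized potentials are those of Gigli--Mosconi \cite{GM}. The use of determinants is modelled on Cabr\'e \cite{Cab} and Cordero-Erausquin--McCann--Schmuckenschl\"ager \cite{CMS}, and the perturbation to a generic pair of points on Mondino--Semola \cite{MS}.

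\subsection*{Disclosure on AI assistance}
This paper was written by an AI system.

\section{Properties of Ricci limit spaces}\label{sec:prelim}

Let $M_i\to X$ be as in Theorem~\ref{thm:main}, and put $K:=(m-1)\kappa$. After passing to a subsequence, the normalized volume measures $\nu_i$ converge to a measure $\nu$, and $(X,d,\nu)$ is an $\RCD((n-1)\kappa,n)$ space. Unless stated otherwise, the Laplacian $\Delta$, the heat semigroup $P_t$, its kernel $p_t^x=p_t(x,\cdot)$ and the phrase ``a.e.'' refer to $\nu$. We write $g=\la\cdot,\cdot\ra$ for the metric on the tangent module, and
\[
d_q:=d(q,\cdot),\qquad c(x,y):=\tfrac12d(x,y)^2,\qquad c_q:=c(q,\cdot).
\]
Inequalities $\Delta f\leq C$ are distributional. Let $\D$ be the algebra of compactly supported Lipschitz functions with bounded Laplacian. Everything in this section also applies to $X\times X$, with $2m$ in place of $m$.

We use the following known facts.

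\begin{enumerate}
\item[(F1)] $X$ is locally doubling and satisfies a local Poincar\'e inequality, and $\Delta c_q\leq C$ on bounded sets. The heat kernel has two-sided Gaussian bounds, and for $t\leq1$
\[
t^{1/2}|\nabla p_t^x|+t|\Delta p_t^x|\leq Cp^x_{Ct}\leq C'p_t(x,x).
\]
See \cite{CC,JLZ}.

\item[(F2)] $\D$ contains cut-off functions, and functions with locally bounded Laplacian are locally Lipschitz, with estimates \cite{Jiang}. Each $h\in\D$ has a Hessian with $\|\nabla^2h\|_2\leq C(\|\Delta h\|_2+\|\nabla h\|_2)$. The usual product, chain and locality rules hold \cite{Gig}.

\item[(F3)] There is a Borel set $X_0$ of full measure such that
\[
\nu=\theta\mu,\qquad\mu:=\HH^m|_{X_0},\qquad0<\theta<\infty,
\]
and $(4\pi t)^{m/2}p_t(x,x)\to1/\theta(x)$ a.e. as $t\to0$. Almost all of $X$ is covered by countably many disjoint \emph{charts} $(A,u)$. Here $A\subset X_0$ is compact and $u\in\D^m$ is bi-Lipschitz on $A$. The function $\theta$ and the matrix $G=(\la\nabla u_a,\nabla u_b\ra)$ are continuous and positive on $A$, and $u$ carries $\sqrt{\det G}\,\mu|_A$ to Lebesgue measure on $u(A)$. See \cite{CC,AHT,BPS}.

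\item[(F4)] Fix finitely many locally Lipschitz functions $f_a$. At a.e. $x$ the rescalings of $X$ converge to $\R^m$ with a multiple of Lebesgue measure. The functions $(f_a-f_a(x))/r$ subconverge, locally uniformly and strongly in $W^{1,2}_{loc}$, to linear functions with Gram matrix $\la\nabla f_a,\nabla f_b\ra(x)$ \cite{Ch,AH}. In particular $|\nabla f_a|$ equals the descending slope of $f_a$ a.e.

\item[(F5)] Let $\pi_0$ and $\pi_1=\rho_1\nu$ be compactly supported probability measures. They are joined by a unique optimal plan $\pi$ on geodesics $\gamma:[0,1]\to X$. For $0<s\leq1$ the map $\gamma\mapsto\gamma_s$ is injective on a set of full $\pi$-measure, its law is $\pi_s=\rho_s\nu$, and
\[
\rho_s(\gamma_s)\leq C(s)\rho_1(\gamma_1)\quad\pi\text{-a.e.},
\]
where $C$ is continuous on $(0,1]$ and $C(1)=1$ \cite{GRS,CM1}. Also, for a closed set $\Sigma$, a.e. point outside $\Sigma$ is interior to a geodesic minimizing the distance from $\Sigma$ \cite{CM2}.
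\end{enumerate}

We will differentiate distance functions twice by touching them with elements of $\D$.

\begin{lma}\label{lma:obstacle}
Let $f^-\leq f^+$ be Lipschitz on $B_{2R}$, with $\Delta f^+\leq C$ and $\Delta f^-\geq-C$. Then there is $h\in\D$ with $f^-\leq h\leq f^+$ on $B_R$. Moreover $|h|$, $|\nabla h|$ and $|\Delta h|$ are bounded in terms of $n,\kappa,R,C$ and $\sup|f^\pm|$.
\end{lma}
\begin{proof}
Minimize the Dirichlet energy on $B_{2R}$ among functions between $f^-$ and $f^+$ with the boundary values of $f^+$. By the Lewy--Stampacchia inequality \cite{GM}, the Laplacian of the minimizer lies between $-C$ and $C$. Now apply (F2) and multiply by a cut-off function.
\end{proof}

\begin{lma}\label{lma:touch}
Let $w\geq0$ be Lipschitz with $\Delta w\leq C$ on an open set. At every density point $x$ of $\{w=0\}$,
\[
\fint_{B_r(x)}w\,d\nu=o(r^2),\qquad\fint_{B_r(x)}|\nabla w|\,d\nu=o(r).
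\]
\end{lma}
\begin{proof}
The function $W=w+r^2$ satisfies $\Delta W\leq Cr^{-2}W$, and its infimum on $B_r(x)$ is $r^2$. Moser's weak Harnack inequality gives $\fint_{B_{2r}}W^{p}\leq Cr^{2p}$ for some $p\in(1,2)$. Fix $l\in(1,p)$. Testing with $\psi^2W^{1-l}$, where $\psi$ is a cut-off function, gives
\[
\fint_{B_r}|\nabla W|^2W^{-l}\leq Cr^{-2}\fint_{B_{2r}}W^{2-l}\leq Cr^{2-2l}.
\]
Both $w$ and $\nabla w$ vanish a.e. outside $\{w>0\}$, which occupies a fraction $\eta=o(1)$ of $B_r$. H\"older's inequality now yields $\fint w\leq Cr^2\eta^{1-1/p}$ and $\fint|\nabla w|\leq Cr\eta^{(1-l/p)/2}$.
\end{proof}

\begin{lma}\label{lma:taylor}
Let $h\in\D$ and let $(A,u)$ be a chart. For a.e. $x\in A$ there is a polynomial $Q$ of degree at most two with $\fint_{B_r(x)}|h-Q(u)|\,d\nu=o(r^2)$. Moreover there is a measurable vector field $H$ on $X$, independent of $h$, such that
\begin{equation}\label{eqn:H}
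\Delta h=\tr\nabla^2h+\la H,\nabla h\ra\quad\text{a.e.}
\end{equation}
\end{lma}
\begin{proof}
Put $\tilde h=h-Q(u)$. The quantities $|\nabla\tilde h|^2$, $|\nabla^2\tilde h|^2$ and $\Delta\tilde h$ are polynomials in the coefficients of $Q$, with coefficients in $L^1_{loc}$. Let $x$ be a Lebesgue point of all these functions. Since the $\nabla u_a(x)$ form a basis, we can choose $Q$ so that $\tilde h$, $\nabla\tilde h$ and $\nabla^2\tilde h$ vanish at $x$. Using $|\nabla|\nabla\tilde h||\leq|\nabla^2\tilde h|$ and summing the Poincar\'e inequality over dyadic balls, we get first $\fint_{B_r}|\nabla\tilde h|=o(r)$ and then $\fint_{B_r}|\tilde h|=o(r^2)$.

It follows that $P_t\tilde h(x)=o(t)$, so $\Delta\tilde h(x)=0$. The operator $\Delta-\tr\nabla^2$ obeys the first order chain rule. Hence \eqref{eqn:H} holds if we define $H$ on $A$ by $\la H,\nabla u_a\ra=\Delta u_a-\tr\nabla^2u_a$.
\end{proof}

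For a locally Lipschitz function $f$ of at most quadratic growth, set
\[
\bar\Delta f:=\limsup_{t\to0}\frac{P_tf-f}{t},\qquad Lf:=\bar\Delta f-\la H,\nabla f\ra.
\]
Suppose that $\Delta f\leq C$ and $h\leq f$ on an open set, with $h\in\D$. By Lemma~\ref{lma:touch}, the Gaussian bounds and \eqref{eqn:H}, in that open set we have
\begin{equation}\label{eqn:contact}
\nabla f=\nabla h,\quad\bar\Delta f=\Delta h,\quad Lf=\tr\nabla^2h\qquad\text{a.e. on }\{f=h\}.
\end{equation}
We call such a set $\{f=h\}$ a \emph{contact set} of $f$.

\begin{lma}\label{lma:cover}
For each $q\in X$, countably many contact sets of $c_q$ cover almost all of $X$. The same holds for $c$ on $X\times X$.
\end{lma}
\begin{proof}
Both functions are multiples of $f=\frac12\mathrm{dist}(\cdot,\Sigma)^2$, where $\Sigma$ is a point or the diagonal. In either space, put
\begin{equation}\label{eqn:barrier}
f_\delta(z):=\sup_{z'}\left(\frac{f(z')}{1+\delta}-\frac{\mathrm{dist}(z,z')^2}{2\delta}\right)\leq f(z).
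\end{equation}
On bounded sets $\Delta f\leq C$ and $\Delta f_\delta\geq-C_\delta$. Equality holds in \eqref{eqn:barrier} if a minimizing geodesic from $\Sigma$ to $z$ remains minimizing when prolonged by the factor $1+\delta$. Now apply Lemma~\ref{lma:obstacle} and (F5).
\end{proof}

\begin{rem}\label{rem:hess}
We define $\nabla^2c_q:=\nabla^2h$ on each contact set. For any linear combination $u$ of squared distance functions, we then have
\[
2\nabla^2c_q(\nabla u,\nabla u)=2\la\nabla u,\nabla\la\nabla c_q,\nabla u\ra\ra-\la\nabla c_q,\nabla|\nabla u|^2\ra\quad\text{a.e.},
\]
with gradients taken in the approximate sense. Such $\nabla u$ generate the tangent module. Thus $\nabla^2c_q$ is well defined, and depends only on $d$ and the null sets of $\nu$. If $X$ is smooth, it agrees a.e. with the classical Hessian.
\end{rem}

\section{Hessian comparison on collapsed limits}

This is the only section in which the bound on $\Ric_k$ is used directly.

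\begin{prop}\label{prop:hess}
Let $q\in X$. At a.e. point of $X$, every tangent subspace $P$ of dimension $j\geq k+1$ satisfies
\begin{equation}\label{eqn:hess}
\tr_P\nabla^2c_q\leq j-\frac\kappa3\left(j\,d_q^2-|\nabla^Pc_q|^2\right),
\end{equation}
where $\nabla^P$ denotes the component of the gradient in $P$. In particular,
\begin{equation}\label{eqn:lap}
Lc_q\leq m-\frac K3d_q^2\quad\text{a.e.}
\end{equation}
\end{prop}
\begin{proof}
Take $q_i\in M_i$ converging to $q$. We first work on $M_i$ and drop the index. Put
\[
E:=g-\frac\kappa3\left(d_q^2\,g-dc_q\otimes dc_q\right).
\]
Off the cut locus, $E-\nabla^2c_q$ annihilates $\nabla d_q$. The index lemma, applied to parallel fields multiplied by a linear function, shows that its trace is non-negative on every $k$-plane normal to $\nabla d_q$. Hence any $j\geq k+1$ of its eigenvalues have non-negative sum. Moreover $c_q$ is locally semiconcave, so the singular part of its Hessian is non-positive. Therefore
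\begin{equation}\label{eqn:smooth}
\la T,\nabla^2c_q\ra\leq\la T,E\ra
\end{equation}
as distributions, for any smooth tensor $T$ which at each point is a non-negative multiple of an orthogonal projection of rank $j$.

On $X$, fix a contact set $\{c_q=h\}$ and functions $u_1,\dots,u_j\in\D$. Every $f\in\D$ is a strong $W^{1,2}$ limit of smooth functions $f_i$ on $M_i$ which are uniformly Lipschitz and have $\Delta f_i$ bounded in $L^2$. Indeed, one solves $(\lambda-\Delta)f_i=F_i$, where $\lambda$ is large and the $F_i$ are uniformly bounded smooth approximations of $(\lambda-\Delta)f$. By Bochner's formula the Hessians of $f_i$ are bounded in $L^2$, and by \cite{AH} they converge weakly to $\nabla^2f$. We approximate $h$ and $u$ in this way. We may assume that the measures $|\nabla^2u_i|^2\nu_i$ converge weakly to a finite measure $\omega$.

Let $\eta\geq0$ be a smooth function with compact support in the positive definite $j\times j$ matrices. On $X$ and on each $M_i$, let $G$ be the Gram matrix of $\nabla u$, and set
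\[
T:=\eta(G)\sum_{a,b}(G^{-1})_{ab}\nabla u_a\otimes\nabla u_b.
\]
Then $T_i$ is admissible in \eqref{eqn:smooth}, with $|T_i|\leq C$ and $|\mathrm{div}\,T_i|\leq C|\nabla^2u_i|$. Put $w=c_q-h$ and $\psi=(1-d_x/r)_+$. Integration by parts on $M_i$ gives
\[
\int\psi\la T,\nabla^2h-E\ra\,d\nu_i\leq\int\la\nabla w,T\nabla\psi+\psi\,\mathrm{div}\,T\ra\,d\nu_i.
\]
The tensors $T_i$ converge strongly in $L^2_{loc}$. So do the $\nabla c_{q_i}$, since $|\nabla c_{q_i}|=d_{q_i}$. Letting $i\to\infty$, with $B=\overline{B_r(x)}$, we obtain
\[
\int\psi\la T,\nabla^2h-E\ra\,d\nu\leq\frac Cr\int_B|\nabla w|\,d\nu+C\,\omega(B)^{1/2}\left(\int_B|\nabla w|^2d\nu\right)^{1/2}.
\]

At a.e. point $x$ of the contact set, $\omega(B)=O(\nu(B))$ as $r\to0$. The right hand side is then $o(\nu(B))$ by Lemma~\ref{lma:touch}. Lebesgue differentiation gives $\la T,\nabla^2h-E\ra\leq0$ a.e. on the contact set. Letting $\eta$ vary, and letting the $u_a$ run over rational combinations of chart functions, we obtain \eqref{eqn:hess} for a dense set of subspaces, and hence for all. Since $m\geq k+1$, we may take $j=m$. Together with \eqref{eqn:contact} this gives \eqref{eqn:lap}.
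\end{proof}

\section{Transport of the Hausdorff measure}

In this section we show that $L$ governs the distortion of $\mu$ along optimal transports. So far $\mu$ is only known to be $\sigma$-finite. The first lemma is a weak form of the identity $H=\nabla\log\theta$.

\begin{lma}\label{lma:heat}
Let $Z_t(x):=p_t(x,x)$ and $h\in\D$. For $t\leq1$,
\[
\|\la\nabla h,\nabla\log Z_t\ra\|_2\leq C\left(\|\nabla^2h\|_2+\|\Delta h\|_2\right),
\]
and $\la\nabla h,\nabla\log Z_t\ra\to-\la H,\nabla h\ra$ weakly in $L^2$ as $t\to0$.
\end{lma}
\begin{proof}
Fix $x$ and write $p_s=p_s^x$. For $t/2\leq s<t$ put
\[
F(s):=\int p_{t-s}\la\nabla h,\nabla p_s\ra\,d\nu.
\]
Differentiating and integrating by parts,
\begin{align*}
F'(s)&=\int\la\nabla p_{t-s},\nabla\la\nabla h,\nabla p_s\ra\ra+\la\nabla p_s,\nabla\la\nabla h,\nabla p_{t-s}\ra\ra-p_{t-s}\Delta p_s\,\Delta h\\
&=\int2\nabla^2h(\nabla p_s,\nabla p_{t-s})-\big(\la\nabla p_s,\nabla p_{t-s}\ra+p_{t-s}\Delta p_s\big)\Delta h.
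\end{align*}
Clearly $F(t/2)=-\frac12\int p_{t/2}^2\Delta h$. By the semigroup property,
\[
F(s)=\int p_{s-t/2}(x,y)\,P_{t-s}\big(\la\nabla h,\nabla p^y_{t/2}\ra\big)(x)\,d\nu(y).
\]
As a function of $x$, this tends to $\frac12\la\nabla h,\nabla Z_t\ra$ in $L^1_{loc}$ when $s\to t$, because $Z_t(x)=\int p_{t/2}(x,y)^2d\nu(y)$. So for a.e. $x$,
\begin{equation}\label{eqn:comm}
\la\nabla h,\nabla\log Z_t\ra(x)=\frac1{Z_t(x)}\left(-\int p_{t/2}^2\Delta h\,d\nu+2\int_{t/2}^tF'(s)\,ds\right).
\end{equation}

The right hand side is linear in the pair $(\nabla^2h,\Delta h)$. By (F1), its absolute value is at most
\begin{equation}\label{eqn:dom}
CP_{Ct}f(x)+C\int_0^{t/2}P_{C\sigma}f(x)\frac{d\sigma}{\sqrt{t\sigma}},\qquad f:=|\nabla^2h|+|\Delta h|.
\end{equation}
This proves the $L^2$ bound. It remains to find the pointwise limit of the right hand side of \eqref{eqn:comm} at a.e. point $x$ of a chart $(A,u)$.

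Write $\nabla^2h=\sum S_{ab}\,du_a\otimes du_b$ at $x$. By \eqref{eqn:dom} and Lebesgue differentiation, we may replace $\Delta h$ by the constant $\Delta h(x)$, and $\nabla^2h$ by $\sum S_{ab}\,du_a\otimes du_b$ with constant coefficients. The terms containing $\Delta h$ then add up to exactly $-\Delta h(x)$. For the other term, rescale so that $t=1$. By (F4) and the strong $W^{1,2}$ convergence of heat kernels \cite{AH,AHT},
\[
\frac4{Z_t(x)}\int_{t/2}^t\int\la\nabla u_a,\nabla p_s\ra\la\nabla u_b,\nabla p_{t-s}\ra\,d\nu\,ds
\]
tends to its Euclidean value, the singularity at $s=t$ being dominated as in \eqref{eqn:dom}. On $\R^m$ one has $\int\nabla p_s\otimes\nabla p_{t-s}=Z_t\,g/(2t)$, so this value is $G_{ab}(x)$. The limit is therefore $\tr\nabla^2h(x)-\Delta h(x)$, and we conclude by \eqref{eqn:H}.
\end{proof}

Let $\pi$ be a plan as in (F5), with $\rho_1$ bounded. Choose continuous Kantorovich potentials $\varphi_0,\varphi_1$ on the supports of $\pi_0,\pi_1$. Thus $\varphi_1(y)-\varphi_0(x)\leq c(x,y)$, with equality at the endpoints of $\pi$-a.e. geodesic. For $0<s<1$ put
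\[
\varphi_s(x):=\inf_y\left(\varphi_0(y)+\frac{c(x,y)}s\right),\qquad\bar\varphi_s(x):=\sup_y\left(\varphi_1(y)-\frac{c(x,y)}{1-s}\right).
\]
Then $\bar\varphi_s\leq\varphi_s$, with equality on $\operatorname{supp}\pi_s$. For $a<b$,
\begin{equation}\label{eqn:HJ}
\max\big\{\varphi_b(y)-\varphi_a(x),\ \bar\varphi_b(y)-\bar\varphi_a(x)\big\}\leq\frac{c(x,y)}{b-a},
\end{equation}
and both terms attain equality at $(\gamma_a,\gamma_b)$ for $\pi$-a.e. $\gamma$. Denote by $\varrho_s:=\theta\rho_s$ the density of $\pi_s$ with respect to $\mu$.

\begin{prop}\label{prop:jac}
For $0<a<b<1$ and $\pi$-a.e. $\gamma$,
\begin{equation}\label{eqn:jac}
\log\varrho_a(\gamma_a)-\log\varrho_b(\gamma_b)=\int_a^bL\varphi_s(\gamma_s)\,ds.
\end{equation}
Moreover $\limsup\varrho_s(\gamma_s)\leq\varrho_1(\gamma_1)$ holds $\pi$-a.e. along some sequence $s\to1$.
\end{prop}
\begin{proof}
On bounded sets we have $\Delta\varphi_s\leq C$ and $\Delta\bar\varphi_s\geq-C$. Lemma~\ref{lma:obstacle} gives $h_s\in\D$ with $\bar\varphi_s\leq h_s\leq\varphi_s$ on a large ball. The bounds on $h_s$ and $\rho_s$ are uniform for $s\in[a,b]$. By \eqref{eqn:contact}, $\Delta h_s=\bar\Delta\varphi_s$ and $\nabla h_s=\nabla\varphi_s$ hold $\pi_s$-a.e.

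We first differentiate the entropy $e(s):=\int\log\rho_s\,d\pi_s$. The evolution variational inequality of the heat flow \cite{AGS,EKS} gives
\[
e(s')-e(s)\geq\limsup_{t\to0}\frac{W_2^2(P_t\pi_s,\pi_{s'})-W_2^2(\pi_s,\pi_{s'})}{2t}-C(s'-s)^2.
\]
We bound $W_2^2(P_t\pi_s,\pi_{s'})$ from below by Kantorovich duality and \eqref{eqn:HJ}, using $\bar\varphi$ if $s'>s$ and $\varphi$ if $s'<s$. Since $\bar\varphi_s\leq h_s\leq\varphi_s$ with equality on $\operatorname{supp}\pi_s$, in both cases the quotient is at least
\[
-(s'-s)\int\frac{P_th_s-h_s}t\,d\pi_s-o(1).
\]
Hence $e(s')-e(s)\geq-(s'-s)\int\Delta h_s\,d\pi_s-C(s'-s)^2$ for all $s,s'\in[a,b]$. So $e$ is Lipschitz, and
\begin{equation}\label{eqn:ent}
\int\big(\log\rho_a(\gamma_a)-\log\rho_b(\gamma_b)\big)\,d\pi=\int_a^b\!\!\int\bar\Delta\varphi_s\,d\pi_s\,ds.
\end{equation}

Next we differentiate $\log\theta$. As $\log Z_t$ is locally Lipschitz, the first order differentiation formula along Wasserstein geodesics \cite{Gig2} gives
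\[
\int\big(\log Z_t(\gamma_b)-\log Z_t(\gamma_a)\big)\,d\pi=\int_a^b\!\!\int\la\nabla\log Z_t,\nabla\varphi_s\ra\,d\pi_s\,ds.
\]
Suppose for the moment that $\log((4\pi t)^{m/2}Z_t)$ converges to $-\log\theta$ uniformly at $\gamma_a$ and $\gamma_b$, along a sequence $t\to0$. Then Lemma~\ref{lma:heat}, applied to each $h_s$, and dominated convergence in $s$ give
\begin{equation}\label{eqn:theta}
\int\big(\log\theta(\gamma_a)-\log\theta(\gamma_b)\big)\,d\pi=-\int_a^b\!\!\int\la H,\nabla\varphi_s\ra\,d\pi_s\,ds.
\end{equation}

The normalized restriction of $\pi$ to a set of positive measure is optimal, with the same potentials. By the injectivity in (F5), restriction multiplies all $\rho_s(\gamma_s)$ by the same constant. By (F3) and Egorov's theorem, \eqref{eqn:ent} and \eqref{eqn:theta} therefore hold for the restriction of $\pi$ to every subset of a set of nearly full measure. Adding them proves \eqref{eqn:jac}.

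Finally, the $\rho_s$ are uniformly bounded near $s=1$, so Lusin's theorem gives $\theta(\gamma_s)\to\theta(\gamma_1)$ in $\pi$-measure. With (F5), this proves the last assertion.
\end{proof}

\subsection{Bishop's inequality}
For $x$ in a chart $(A,u)$, define
\[
\Lambda_x(y):=-G(x)^{-1/2}\big(\la\nabla c_y,\nabla u_a\ra(x)\big)_{a=1}^m\in\R^m.
\]
This plays the role of $\exp_x^{-1}(y)$. It is defined for a.e. $(x,y)$, and $|\Lambda_x(y)|=d(x,y)$.

\begin{prop}\label{prop:bishop}
For a.e. $x\in A$,
\begin{equation}\label{eqn:bishop}
(\Lambda_x)_*\big(e^{Kd_x^2/6}\mu\big)\leq\Leb.
\end{equation}
In particular, $\mu$ is finite on bounded sets.
\end{prop}
\begin{proof}
Let $T_s(x,y)$ be the point at time $s$ on the geodesic from $x$ to $y$, which is unique for a.e. $y$. Apply Proposition~\ref{prop:jac} with $\pi_0=\delta_x$, so that $\varphi_s=c_x/s$. If $\gamma$ has length $\ell$, then \eqref{eqn:lap} gives $L\varphi_s(\gamma_s)\leq m/s-Ks\ell^2/3$. Hence
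\[
\varrho_s(\gamma_s)\leq s^{-m}e^{-K(1-s^2)\ell^2/6}\varrho_1(\gamma_1).
\]
Exhausting $X$ by compact sets on which $1/\theta$ is bounded, we obtain
\begin{equation}\label{eqn:mcp}
T_s(x,\cdot)_*\big(e^{K(1-s^2)d_x^2/6}\mu\big)\leq s^{-m}\mu.
\end{equation}

Fix such a compact set $Y$, and let $s\to0$. For each $y\in Y$, (F5) shows that $T_s(\cdot,y)_*(\nu|_A)\leq C\nu$. This measure is supported in the $Cs$-neighborhood of the compact set $A$. So the set of $(x,y)\in A\times Y$ with $T_s(x,y)\notin A$ has measure tending to zero. Moreover, for a.e. $(x,y)$,
\[
\Lambda^s_x(y):=G(x)^{-1/2}\,\frac{u(T_s(x,y))-u(x)}s\longrightarrow\Lambda_x(y).
\]
Indeed, in the blow-up (F4) of $u$ and $d_y$ at $x$, the geodesic becomes the ray of steepest descent of the linear limit of $d_y$.

By \eqref{eqn:mcp} and (F3), $\Lambda_x^s$ carries the restriction of $e^{K(1-s^2)d_x^2/6}\mu$ to $\{y\in Y:T_s(x,y)\in A\}$ to a measure which is at most $(1+o(1))\Leb$. For a.e. $x$ we may pass to the limit along a subsequence, and then let $Y$ exhaust $X$. This proves \eqref{eqn:bishop}. Finiteness follows from $|\Lambda_x|=d_x$.
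\end{proof}

We now restate \eqref{eqn:bishop} as a bound on the mixed Hessian of $c$. Let $(A,u)$ and $(A',v)$ be charts, with Gram matrices $G$ and $G'$. Apply Lemmas~\ref{lma:touch}, \ref{lma:taylor} and \ref{lma:cover} on $X\times X$. They show that $c$, written in the coordinates $(u,v)$, has an approximate Taylor polynomial of order two at a.e. point. By Liu--Tai \cite{LT}, such a function agrees with a $C^2$ function outside a set of arbitrarily small measure. Thus almost all of $A\times A'$ is covered by countably many compact sets $S$ on which
\begin{equation}\label{eqn:C2}
c(x,y)=F(u(x),v(y)),\qquad F\in C^2(\R^m\times\R^m).
\end{equation}
On $S$ we set $\mathsf B(x,y):=G(x)^{1/2}\,(\partial_u\partial_vF)\,G'(y)^{1/2}$. Let $\|\mathsf B\|_1$ denote the sum of its singular values.

\begin{cor}\label{cor:mixed}
At a.e. $(x,y)\in S$ we have $\|\mathsf B\|_1\geq m+\frac K6d(x,y)^2$.
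\end{cor}
\begin{proof}
By locality and the chain rule, $\Lambda_x(y)=-G(x)^{1/2}\partial_uF(u(x),v(y))$ a.e. on $S$. Fix a typical $x$, and let $Y$ be a compact set of points $y$ at which this holds. By \eqref{eqn:bishop} and the area formula,
\[
\int_Ye^{Kd_x^2/6}d\mu\leq\Leb(\Lambda_x(Y))\leq\int_Y|\det\mathsf B(x,y)|\,d\mu(y).
\]
Hence $|\det\mathsf B|\geq e^{Kd^2/6}$ a.e., and so $\|\mathsf B\|_1\geq m|\det\mathsf B|^{1/m}\geq m+Kd^2/6$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The bounds \eqref{eqn:lap} and Corollary~\ref{cor:mixed} hold for a.e. pair of points, whereas an optimal plan lives on a null set of pairs. To pass from one to the other we use the Alexandrov--Bakelman--Pucci estimate of Mondino--Semola, in the following form.

\begin{lma}[\cite{MS}]\label{lma:ABP}
Let $\Psi\geq0$ be a locally Lipschitz function on a finite dimensional $\RCD$ space with measure $\mathfrak m$. Suppose that $\Psi(z_0)=0$, and that $\Delta\Psi\leq C$ near $z_0$. For $\e,r>0$, let $E_r\subset\overline{B_{2r}(z_0)}$ be the set of points which minimize $\Psi+\frac\e2\mathrm{dist}(\cdot,z)^2$ for some $z\in\overline{B_r(z_0)}$. Then, for each $\e>0$,
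\[
\liminf_{r\to0}\frac{\mathfrak m(E_r)}{\mathfrak m(B_r(z_0))}>0.
\]
\end{lma}

\begin{prop}\label{prop:two}
Let $\pi$ be as in Proposition~\ref{prop:jac}. Let $0<a<b<1$, $\tau:=b-a$ and $\a,\b>0$. For $\pi$-a.e. $\gamma$, of length $\ell$,
\begin{equation}\label{eqn:two}
\b^2L\varphi_b(\gamma_b)-\a^2L\varphi_a(\gamma_a)\leq\frac{m(\a-\b)^2}\tau-\frac{K\tau\ell^2}3(\a^2+\a\b+\b^2).
\end{equation}
\end{prop}
\begin{proof}
On $X\times X$ consider
\[
\Psi(x,y):=\varphi_a(x)+\frac{c(x,y)}\tau-\bar\varphi_b(y).
\]
By \eqref{eqn:HJ}, $\Psi$ is non-negative and vanishes at $z_0=(\gamma_a,\gamma_b)$. Also $\Delta\Psi\leq C$ locally. Since $\pi_a,\pi_b\ll\nu$, we may assume that $L\varphi_a$ and $|H|$ are finite and approximately continuous at $\gamma_a$, and likewise for $L(-\bar\varphi_b)$ and $|H|$ at $\gamma_b$. Applying \eqref{eqn:contact} to $h_b\leq\varphi_b$ and to $-h_b\leq-\bar\varphi_b$, we may also assume that $L(-\bar\varphi_b)=-L\varphi_b$ at $\gamma_b$.

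Call a pair $(x,y)$ \emph{good} if the following hold:
\begin{enumerate}
\item[(a)] It is a density point of a set $S$ as in \eqref{eqn:C2}, and $x$ and $y$ are density points of the two slices of $S$ through it.
\item[(b)] Corollary~\ref{cor:mixed} holds at $(x,y)$, and (F4) holds for $u$ at $x$ and for $v$ at $y$.
\item[(c)] Both $Lc_y(x)$ and $Lc_x(y)$ are at most $m-Kd(x,y)^2/3$.
\item[(d)] $|\nabla\Psi(\cdot,y)|(x)$ and $|\nabla\Psi(x,\cdot)|(y)$ equal the corresponding descending slopes.
\end{enumerate}
By Fubini's theorem a.e. pair is good. Fix $\e>0$. By Lemma~\ref{lma:ABP}, for all small $r$ there is a good pair $(x,y)\in E_r$ at which the four approximately continuous functions above are within $\e$ of their values at $z_0$. This pair minimizes
\[
\Psi'(x',y'):=\Psi(x',y')+\e c_{z_1}(x')+\e c_{z_2}(y')
\]
for some $(z_1,z_2)$ at distance at most $r$ from it. Define the non-negative functions
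\[
f_1:=\Psi'(\cdot,y)-\Psi'(x,y),\qquad f_2:=\Psi'(x,\cdot)-\Psi'(x,y).
\]

\begin{claim}\label{claim:couple}
We have $\a^2\bar\Delta f_1(x)+\b^2\bar\Delta f_2(y)\geq2\a\b\,\tau^{-1}\|\mathsf B(x,y)\|_1$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:couple}]
Put $N(x',y'):=c(x',y)+c(x,y')-c(x',y')-c(x,y)$. By minimality,
\begin{equation}\label{eqn:min}
f_1(x')+f_2(y')\geq\tau^{-1}N(x',y')_+.
\end{equation}
Consider the probability measures $\sigma_t=p^x_{\a^2t}\nu$ and $\sigma'_t=p^y_{\b^2t}\nu$, and the variables
\[
\xi:=G(x)^{-1/2}\frac{u(x')-u(x)}{\a\sqrt{2t}},\qquad\zeta:=G'(y)^{-1/2}\frac{v(y')-v(y)}{\b\sqrt{2t}}.
\]
By (b), their laws under $\sigma_t$ and $\sigma_t'$ tend to the standard Gaussian as $t\to0$. By (a), the points $(x',y)$, $(x,y')$ and $(x',y')$ all lie in $S$ with $\sigma_t\otimes\sigma_t'$-probability tending to one. Taylor's formula for $F$ then shows that
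\begin{equation}\label{eqn:prob}
t^{-1}N+2\a\b\,\xi^{T}\mathsf B\zeta\longrightarrow0\quad\text{in probability.}
\end{equation}

Choose an orthogonal matrix $O$ with $-\tr(\mathsf BO)=\|\mathsf B\|_1$, and finitely many disjoint cubes $Q_j\subset\R^m$. Condition $\sigma_t$ on $\{\xi\in Q_j\}$ and $\sigma_t'$ on $\{\zeta\in OQ_j\}$. Multiply the product of the two conditioned measures by the smaller of the probabilities of these two events. Let $\Gamma_t$ be the sum of the resulting measures over $j$. The marginals of $\Gamma_t$ are at most $\sigma_t$ and $\sigma'_t$, so \eqref{eqn:min} gives
\[
P_{\a^2t}f_1(x)+P_{\b^2t}f_2(y)\geq\tau^{-1}\int N_+\,d\Gamma_t.
\]
Moreover $\Gamma_t\leq C\sigma_t\otimes\sigma_t'$ for small $t$, so \eqref{eqn:prob} also holds for $\Gamma_t$.

Divide by $t$ and let $t\to0$. Then let the cubes become small and fill $\R^m$. The joint law of $(\xi,\zeta)$ tends to that of $(\xi,O\xi)$ with $\xi$ standard Gaussian. The claim follows, since the mean of $(-\xi^T\mathsf BO\xi)_+$ is at least $\|\mathsf B\|_1$.
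\end{proof}

By minimality and (d), $|\nabla\Psi(\cdot,y)|(x)\leq\e r$. Also $\bar\Delta c_{z_1}(x)\leq C$ by (F1). Hence
\[
\bar\Delta f_1(x)\leq L\varphi_a(x)+\tau^{-1}Lc_y(x)+\e r|H|(x)+C\e.
\]
The same holds for $f_2$ at $y$, with $-\bar\varphi_b$ in place of $\varphi_a$. Insert these bounds, (b) and (c) into Claim~\ref{claim:couple}. Letting $r\to0$ and then $\e\to0$, we get
\begin{multline*}
\b^2L\varphi_b(\gamma_b)-\a^2L\varphi_a(\gamma_a)\\
\leq\frac{\a^2+\b^2}\tau\left(m-\frac{K\tau^2\ell^2}3\right)-\frac{2\a\b}\tau\left(m+\frac{K\tau^2\ell^2}6\right),
\end{multline*}
which is \eqref{eqn:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi_0,\pi_1$ have compact supports and bounded densities with respect to $\nu$. Put $y(s):=L\varphi_s(\gamma_s)$. By Fubini's theorem, for $\pi$-a.e. $\gamma$ the inequality \eqref{eqn:two} holds for a.e. $(a,b)$ and all $\a,\b>0$.

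Taking $\a=\b=1$ shows that $y(s)+K\ell^2s$ agrees a.e. with a non-increasing function, which we use as its representative. At a point $a$ where it is differentiable, take $\a=1$ and $\b=1+\tau y(a)/m$, and let $\tau\to0$. This gives
\[
y'+\frac{y^2}m\leq-K\ell^2.
\]
The inequality also holds distributionally, because the singular part of $y'$ is non-positive. By \eqref{eqn:jac}, the function $J(s):=\varrho_s(\gamma_s)^{-1/m}$ has a continuous version on $(0,1)$ with $J'=yJ/m$. Therefore
\[
J''\leq-\frac{K\ell^2}mJ.
\]

The last assertion of Proposition~\ref{prop:jac}, applied to $\pi$ and to its reverse, controls $J$ at the two endpoints. Sturm comparison now gives, for each $s$ and $\pi$-a.e. $\gamma$,
\begin{equation}\label{eqn:CD}
\varrho_s(\gamma_s)^{-1/m}\geq\sigma^{(1-s)}_{K,m}(\ell)\,\varrho_0(\gamma_0)^{-1/m}+\sigma^{(s)}_{K,m}(\ell)\,\varrho_1(\gamma_1)^{-1/m}.
\end{equation}
Here $s\mapsto\sigma^{(s)}_{K,m}(\ell)$ solves $\sigma''=-K\ell^2\sigma/m$ with boundary values $0$ and $1$. An optimal plan between arbitrary absolutely continuous measures splits into countably many plans of the above type. By the injectivity in (F5), \eqref{eqn:CD} holds for it as well. Since $\mu$ is locally finite by Proposition~\ref{prop:bishop}, the space $(X,d,\mu)$ satisfies the reduced condition $\mathrm{CD}^*(K,m)$.

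In particular $\mu$, like $\nu$, is locally doubling and supports a Poincar\'e inequality. The two measures have the same null sets. By Cheeger \cite{Ch}, for both of them the minimal weak upper gradient of a Lipschitz function is its slope. So the Cheeger energy of $\mu$ is quadratic, and $(X,d,\mu)$ is $\RCD^*(K,m)$. This is equivalent to $\RCD(K,m)$ by \cite{CMi,Li}.

Finally, the Bishop--Gromov inequality gives $\mu(B_r(x))\geq C^{-1}r^m$ for small $r$, locally uniformly in $x$. A covering argument then gives $\HH^m\leq C\mu$ locally. Hence $\HH^m(X\setminus X_0)=0$ and $\mu=\HH^m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
Properties (i) and (ii) hold for every non-collapsed $\RCD$ space by De Philippis--Gigli \cite{DG}, and (iii) holds by Bru\`e--Naber--Semola \cite{BNS}. If $X$ is smooth, then Remark~\ref{rem:hess} shows that \eqref{eqn:hess} holds classically near $q$. Apply it to the span of $\nabla d_q$ and $k$ normal vectors, and use
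\[
\nabla^2c_q(e,e)=1-\tfrac13d_q^2\,\mathrm{sec}(\nabla d_q,e)+O(d_q^3)
\]
for unit normal vectors $e$. Letting $d_q\to0$ gives (iv).
\end{proof}

\section{Uniqueness of tangent cones}

In this section we prove Theorem~\ref{thm:unique}. We work on the $\RCD$ space $(X,d,\mu)$, and from now on $\Delta$ and $\D$ refer to $\mu=\HH^m$. Then $\Delta=\tr\nabla^2$ by \cite{Han}, and Proposition~\ref{prop:hess} remains valid by Remark~\ref{rem:hess}.

Fix $q\in X$. Let $\Theta(r)$ be the ratio of $\mu(B_r(q))$ to the volume of an $r$-ball in the $m$-dimensional space form of curvature $\kappa$. It is non-increasing and at most $1$. Put
\[
\delta(r):=\Theta(2r)-\Theta(6r)+|\kappa|r^2.
\]
We consider either all small $r$ or, for the statement at infinity, all large $r$. In that range $\Theta\geq v>0$ and $\int\delta(r)\,dr/r<\infty$. Constants below depend only on $m$ and $v$.

A Ricci bound controls the deviation from a cone at scale $r$ by $\delta(r)^{1/2}$, which need not be summable. When $m\geq k+2$, the control becomes linear.

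\begin{lma}\label{lma:dini}
For $r$ as above, there is $h\in\D$ which equals $c_q$ at every point of $B_r(q)$ that is the midpoint of a minimizing geodesic from $q$, and which satisfies
\[
\fint_{B_r(q)}|\nabla^2h-g|\,d\mu\leq C\delta(r).
\]
\end{lma}
\begin{proof}
Rescale so that $r=1$, and write $\delta=\delta(1)$. Apply Lemma~\ref{lma:obstacle} on $B_3$ to $c_q$ and to the barrier \eqref{eqn:barrier} with parameter $1$. We obtain $h$ with $|h|+|\nabla h|+|\Delta h|\leq C$, whose contact set $S$ contains all midpoints in $B_3$. By \eqref{eqn:mcp} with $s=1/2$,
\begin{equation}\label{eqn:small}
\mu(B_3\setminus S)\leq C\delta.
\end{equation}

By Proposition~\ref{prop:hess}, a.e. on $S$ any $m-1\geq k+1$ eigenvalues of $(1+C|\kappa|)g-\nabla^2h$ have non-negative sum. The largest eigenvalue of such a tensor lies between $0$ and its trace, and the smallest is at least $-(m-2)$ times the largest. Therefore
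\begin{equation}\label{eqn:alg}
|\nabla^2h-g|\leq C(m-\Delta h)+C|\kappa|\quad\text{a.e. on }S.
\end{equation}

Let $\psi=\psi(d_q)$ be a cut-off function equal to $1$ on $B_2$ and supported in $B_3$. Since $\nabla h=\nabla c_q$ a.e. on $S$,
\[
\int\psi\,(m-\Delta h)\,d\mu=\int(m\psi+d_q\psi')\,d\mu+O(\delta)=O(\delta).
\]
The last equality holds because the middle integral depends only on $\mu(B_s)$ for $2\leq s\leq3$, and vanishes when this is a multiple of $s^m$. By \eqref{eqn:alg}, $m-\Delta h\geq-C\delta$ on $S$. With \eqref{eqn:small}, we get $\int_{B_2}|m-\Delta h|\leq C\delta$. Using \eqref{eqn:alg} again,
\begin{equation}\label{eqn:onS}
\int_{B_1\cap S}|\nabla^2h-g|\,d\mu\leq C\delta.
\end{equation}

Now let $\chi\in\D$ be a cut-off function equal to $1$ on $B_1$ and supported in $B_2$. Bochner's inequality gives
\[
\int\chi|\nabla^2h|^2\leq\int\frac12|\nabla h|^2\Delta\chi+\int\chi(\Delta h)^2+\int\Delta h\,\la\nabla\chi,\nabla h\ra+C\delta.
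\]
We have $|\nabla h|^2=2h$ on $S$. So, up to $O(\delta)$, the three integrals on the right equal $m\int\chi$, $m^2\int\chi$ and $-m^2\int\chi$. It follows that $\int\chi|\nabla^2h-g|^2\leq C\delta$. By \eqref{eqn:small} and the Cauchy--Schwarz inequality, $\int_{B_1\setminus S}|\nabla^2h-g|\leq C\delta$. Together with \eqref{eqn:onS}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
For $h\in\D$ and a.e. $(x,y)$, the second order differentiation formula \cite{GT,Deng} gives
\begin{equation}\label{eqn:pair}
\la\nabla h,\nabla d_y\ra(x)+\la\nabla h,\nabla d_x\ra(y)-d(x,y)=\int_\sigma(\nabla^2h-g)(\sigma',\sigma'),
\end{equation}
where $\sigma$ is the unit speed geodesic from $x$ to $y$. Take $h$ from Lemma~\ref{lma:dini}. By the segment inequality, the absolute value of \eqref{eqn:pair} has mean at most $Cr\delta(r)$ over $B_{r/2}\times B_{r/2}$.

Let $\mu_r$ be the normalized restriction of $\mu$ to $B_r(q)$, and let $\pi$ be the optimal plan from $\delta_q$ to $\mu_R$. For $s\leq1/2$, the measure $\pi_s$ is concentrated on midpoints of minimizing geodesics from $q$. By \eqref{eqn:mcp},
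\begin{equation}\label{eqn:tv}
\pi_s\leq e^{C|\kappa|R^2}\,\frac{\Theta(sR)}{\Theta(R)}\,\mu_{sR}.
\end{equation}
Put $D_s(\gamma,\eta):=d(\gamma_s,\eta_s)/(sR)$. The velocity of $\gamma$ at time $s$ is $\nabla c_q/s$. So, for a.e. $s$, the quantity $s^2R\,\partial_sD_s$ equals the left hand side of \eqref{eqn:pair} at $(\gamma_s,\eta_s)$, with $h$ chosen at the scale $r=2sR$. Integrating in $s$, we obtain
\begin{equation}\label{eqn:cauchy}
\int|D_s-D_{1/2}|\,d(\pi\otimes\pi)\leq C\int_{2sR}^{R}\delta(r)\frac{dr}r.
\end{equation}

Suppose two sequences of scales $r_j$ and $r_j'$, both tending to $0$ or both tending to $\infty$, define two tangent cones. After passing to subsequences, we may assume that $r_j<r_j'$. Take $R=2r_j'$ and $s=r_j/R$. By \eqref{eqn:tv}, the laws of $\gamma_s$ and $\gamma_{1/2}$ are within $o(1)$ of $\mu_{r_j}$ and $\mu_{r'_j}$ in total variation. Their joint law preserves the rescaled distance to $q$. By \eqref{eqn:cauchy}, it also preserves rescaled mutual distances up to $o(1)$ in $L^1$.

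In the limit we get a coupling of the normalized measures on the unit balls of the two tangent cones. It preserves mutual distances and the distance to the base points, so its support is the graph of a pointed isometry between the closed unit balls. Both spaces are metric cones over their base points \cite{DG}, so they are isometric. The assertion about manifolds is the case of a constant sequence, with $X=M$, $m=n$ and $k=n-2$.
\end{proof}

\end{document}
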